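\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\va}{\varphi}
\newcommand{\vr}{\varepsilon}
\newcommand{\sa}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}
\newcommand{\cv}{\mathcal V}
\newcommand{\cx}{\mathcal X}
\newcommand{\inp}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}

\title{The sharp Sobolev inequality for the Dirac operator in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

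\begin{abstract}
We prove that $\|D\va\|_{3/2}\ge(18\pi)^{1/3}\|\va\|_3$ for spinor fields on $\R^3$. Equality holds exactly for the conformal images of $(1+|x|^3)^{-1}\psi_0$, where $\psi_0$ is a constant spinor. This determines the best constant in an inequality considered by Frank and Loss. We deduce it from a sharp energy bound, in terms of the Yamabe constant, for a conformally invariant Dirac system on closed spin three-manifolds. The proof compares an arbitrary solution with a separated solution on the product $\R\times S^2$.

\medskip
\noindent{\bf MSC 2020:} Primary: 53C27; Secondary: 35A23, 35Q41, 46E35

\smallskip
\noindent{\bf Keywords.} Dirac--Sobolev inequality; best constant; Yamabe constant; strongly indefinite functional
\end{abstract}

\section{Introduction}

Let $(M,g)$ be either $\R^3$ or a closed connected Riemannian spin three-manifold whose Dirac operator $D$ is invertible. The Sobolev inequality for $D$ gives rise to two conformal invariants:
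\[
\lambda^+(M)=\inf_{\int\inp{D\va}{\va}>0}\frac{\|D\va\|_{3/2}^2}{\int_M\inp{D\va}{\va}},
\qquad
\Lambda(M)=\inf_{\va\ne0}\frac{\|D\va\|_{3/2}}{\|\va\|_3}.
\]
The infima run over $\va\in L^3$ with $D\va\in L^{3/2}$. H\"older's inequality gives $\Lambda\le\lambda^+$.

The first number is the B\"ar--Hijazi--Lott invariant, which governs the spinorial Yamabe equation $D\va=|\va|\va$ (see \cite{Am,AGHM}). On closed manifolds with positive Yamabe constant
\[
Y(M)=\inf_{v\neq0}\frac{\int_M8|\nabla v|^2+\Scal\,v^2}{\|v\|_6^2},
\]
Hijazi's inequality \cite{Hi86} reads $(\lambda^+)^2\ge\frac38Y$. It yields $\lambda^+(\R^3)^3=27\pi^2/4$, and the extremals come from Killing spinors on $S^3$ \cite{BMW}.

The second number is the best constant in the Sobolev inequality itself. This inequality enters the theory of zero modes \cite{BES,FL1}, and the question of its best constant was raised by Frank and Loss \cite{FL1}. Killing spinors were the natural candidates, but Wang and Zhang \cite{WZ1} showed that they are not extremal. The recent sharp inequality \cite{WZ2} for the curl operator concerns the analogue of $\lambda^+$. To our knowledge the value of $\Lambda(\R^3)$ has remained open. The usual tools do not apply: the kernel of $D^{-1}$ has no sign, and $|D\va|$ does not control $|\nabla|\va||$ pointwise.

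In this paper we compute $\Lambda(\R^3)$ and find all extremals. The Euler--Lagrange equation of $\Lambda$ is the system
\begin{equation}\label{sys}
D\va=|\chi|\chi,\qquad D\chi=|\va|\va .
\end{equation}
Our argument has two features in common with the work of Bartsch and Xu \cite{BX} on the spinorial Yamabe equation on products. A spinor of constant length on one factor reduces a conformally invariant nonlinear Dirac equation to a problem on the other factor. Also, after maximizing in the concave directions, the energy differs from that of the reduced model by a quadratic error. In \cite{BX} the product structure is given and the comparison is asymptotic. Here the solution itself supplies the variable of the reduced problem, and the comparison is an exact inequality.

\subsection{An illustrative example}

For a constant unit spinor $\psi_0$ put
\begin{equation}\label{bubble}
\va_0=\frac{3\,\psi_0}{1+|x|^3},\qquad \chi_0=-\frac{3\,x\cdot\psi_0}{1+|x|^3},
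\end{equation}
where the dot is Clifford multiplication. Since $D(x\cdot\psi_0)=-3\psi_0$, this pair solves \eqref{sys} on $\R^3$. Moreover
\[
\int|\va_0|^3=\int|D\va_0|^{3/2}=18\pi,
\]
so $\Lambda(\R^3)^3\le18\pi$. The length of $\va_0$ is the Aubin--Talenti extremal of the scalar inequality $\dot W^{1,3/2}\subset L^3$ \cite{Ta}. Thus the upper bound is classical, and our contribution is the lower bound.

On the cylinder $\R\times S^2$, with $t=\log|x|$, the pair \eqref{bubble} has separated variables. Each component is a spinor of constant length on $S^2$ times a function of $t$, and
\[
|\va_0|=\frac{3e^{-t/2}}{2\cosh(3t/2)},\qquad |\chi_0|=\frac{3e^{t/2}}{2\cosh(3t/2)}.
\]
Observe that $t=\log(|\chi_0|/|\va_0|)$. This formula makes sense for every solution of \eqref{sys}, and it will define our reduced variable.

\begin{Thm}\label{thmA}
Every $\va\in L^3(\R^3,\C^2)$ with $D\va\in L^{3/2}$ satisfies
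\begin{equation}\label{main}
\|D\va\|_{3/2}\ge(18\pi)^{1/3}\|\va\|_3 .
\end{equation}
Equality holds if and only if $\va$ is the image of $(1+|x|^3)^{-1}\psi_0$, for some $\psi_0\in\C^2$, under an orientation preserving conformal transformation of $\R^3\cup\{\infty\}$.
\end{Thm}

\subsection{Full statement of the results}

Theorem \ref{thmA} follows from an analogue of Hijazi's inequality for \eqref{sys}.

\begin{Thm}\label{thmB}
Let $(M,g)$ be a closed connected spin three-manifold with $Y(M)>0$, and put $\ce_0=\frac8{3\pi}\big(\frac38Y(M)\big)^{3/2}$.
\begin{itemize}
\item[$(1)$] Every nontrivial solution $\va,\chi\in L^3$ of \eqref{sys} satisfies $\int_M|\va|^3\ge\ce_0$. Equality holds if and only if a conformal diffeomorphism onto $S^3=\R^3\cup\{\infty\}$ takes $(\va,\chi)$ to a pair \eqref{bubble}.
\item[$(2)$] We have $\ce_0\le\Lambda(M)^3\le18\pi$. The first inequality is strict unless $M$ is conformal to the round sphere. If the second is strict, then $\Lambda(M)$ is attained.
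\end{itemize}
\end{Thm}

\begin{Cor}\label{cor}
The following inequalities hold on $\R^3$, with optimal constants.
\begin{itemize}
\item[$(1)$] For real vector fields $F\in L^3$,
\[
\big\|(|\dv F|^2+|\curl F|^2)^{1/2}\big\|_{3/2}\ge(18\pi)^{1/3}\|F\|_3 .
\]
\item[$(2)$] For real functions $f$ with $\nabla f\in L^3$, $\|\Delta f\|_{3/2}\ge(18\pi)^{1/3}\|\nabla f\|_3$.
\item[$(3)$] If $D\va=V_1\chi$, $D\chi=V_2\va$ has a nontrivial solution in $L^3$, then $\|V_1\|_3\|V_2\|_3\ge(18\pi)^{2/3}$.
\end{itemize}
\end{Cor}

\begin{Rem}
The system in $(3)$ is the zero mode equation of the massless $4\times4$ Dirac operator with an electrostatic and a Lorentz scalar potential. Our estimates are specific to dimension three and to the conformal exponent $3/2$. We make no claim about other dimensions or exponents.
\end{Rem}

\subsection{Outline of the paper}

Section 2 collects identities for spinors of unit length. Section 3 reduces Theorem \ref{thmA} to an energy bound for \eqref{sys}. In Section 4 we construct weights depending on $t$, prove a pointwise inequality, and integrate it against the Yamabe inequality.

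\section{Spinors and the Dirac operator in dimension three}

\subsection{Algebraic preliminaries}

We write $\inp{\cdot}{\cdot}$ for the real part of the Hermitian product. Clifford multiplication by a vector $X$ is skew and satisfies $X\cdot X\cdot=-|X|^2$. If $\psi$ is a unit spinor and $E_1,E_2,E_3$ is an orthonormal frame, then $\psi,E_1\cdot\psi,E_2\cdot\psi,E_3\cdot\psi$ is a real orthonormal basis of the spinor space. For $i\neq j$, the product $E_i\cdot E_j$ acts as plus or minus the third vector of the frame. A trace-free symmetric tensor $B$ satisfies
\begin{equation}\label{tf}
|B(X,X)|\le\sqrt{2/3}\,|B||X|^2 .
\end{equation}

\subsection{The Dirac operator}

We use the Lichnerowicz formula $D^2=\nabla^*\nabla+\frac14\Scal$. We also use conformal covariance: $D_{f^2g}(f^{-1}\va)=f^{-2}D_g\va$. It shows that $\Lambda$, the system \eqref{sys} and $\int|\va|^3$ are conformally invariant. Together the two formulas imply that $D$ is invertible when $Y(M)>0$.

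The next lemma is a form of Hijazi's energy--momentum identity \cite{Hi95}.

\begin{Lem}\label{unit}
Let $\psi$ be a $C^2$ spinor of length one on an open set. Write $\nabla_X\psi=A(X)\cdot\psi$, and let $B$ be the trace-free symmetric part of $A$. Then $D\psi=(-\tr A+\om)\cdot\psi$ for a vector field $\om$, and
\begin{equation}\label{divom}
\dv\om=\tfrac23(\tr A)^2+\tfrac12|\om|^2-|B|^2-\tfrac14\Scal .
\end{equation}
If $\tr A=0$ and $B=0$, then $\nabla_X\psi=-\frac12(X\cdot\om+\inp X\om)\cdot\psi$.
\end{Lem}

\begin{proof}
In $\sum E_j\cdot A(E_j)$ the symmetric part of $A$ contributes $-\tr A$. The skew part contributes a vector $\om$, which determines it and has twice its squared norm. The last formula of the lemma inverts this correspondence. Hence
\[
|\nabla\psi|^2=\tfrac13(\tr A)^2+\tfrac12|\om|^2+|B|^2,\qquad |D\psi|^2=(\tr A)^2+|\om|^2 .
\]
Since $\inp\om X=\inp{X\cdot\psi}{D\psi}$, we have $\dv\om=|D\psi|^2-\inp\psi{D^2\psi}$. Finally, $|\psi|=1$ gives $\inp\psi{\nabla^*\nabla\psi}=|\nabla\psi|^2$.
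\end{proof}

Now let $(\va,\chi)$ be a $C^2$ solution of \eqref{sys}. Put $u=|\va|$, $w=|\chi|$, and on $\Omega=\{uw>0\}$ put
\[
t=\log(w/u),\qquad b=\sqrt{uw},\qquad c=\cosh\tfrac{3t}2,\qquad s=\sinh\tfrac{3t}2 .
\]
Then $w^2/u=b(c+s)$ and $u^2/w=b(c-s)$. The unit spinors $\hat\va=\va/u$ and $\hat\chi=\chi/w$ determine a function $p$ and a vector field $\nu$ by
\[
\hat\chi=(p-\nu)\cdot\hat\va,\qquad \hat\va=(p+\nu)\cdot\hat\chi,\qquad p^2+|\nu|^2=1 .
\]
Let $A,B,\om$ belong to $\hat\va$, and $A',B',\om'$ to $\hat\chi$, as in Lemma \ref{unit}. Define the vector field $j$ on $M$ by $\inp jX=\inp{X\cdot\chi}\va$, so that $j=b^2\nu$ on $\Omega$.

\begin{Lem}\label{struct}
We have $\dv j=u^3-w^3$ on $M$. On $\Omega$ this equals $-2b^3s$, and
\begin{align*}
\tr A&=-b(c+s)p, & \om&=-\nabla\log u-b(c+s)\nu,\\
\tr A'&=-b(c-s)p, & \om'&=-\nabla\log w+b(c-s)\nu,
\end{align*}
\[
\partial_\nu p=\tfrac23bs\,p|\nu|^2+(B'-B)(\nu,\nu).
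\]
\end{Lem}

\begin{proof}
The first claim is $\dv j=\inp{D\chi}\va-\inp\chi{D\va}$. Dividing the first equation of \eqref{sys} by $u$ gives
\[
D\hat\va+\nabla\log u\cdot\hat\va=b(c+s)(p-\nu)\cdot\hat\va .
\]
This determines $\tr A$ and $\om$. The second equation is treated in the same way. Differentiating $p=\inp{\hat\va}{\hat\chi}$ gives $\partial_Xp=\inp{A'(X)-A(X)}\nu$. Take $X=\nu$.
\end{proof}

\section{Variational setting}

The system \eqref{sys} describes the critical points of the strongly indefinite functional
\[
\mathcal L(\va,\chi)=\int_M\inp{D\va}\chi-\tfrac13|\va|^3-\tfrac13|\chi|^3 ,
\]
which is strictly concave in $\chi$. Maximizing in $\chi$ and then along rays, in the manner of \cite[Section 3]{BX}, gives the level
\[
\inf_{\va\ne0}\max_{\tau>0}\max_\chi\mathcal L(\tau\va,\chi)=\tfrac13\Lambda(M)^3 .
\]
In this section we obtain a solution at this level and study its regularity.

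\subsection{Existence of a ground state}

Let $\cg=D^{-1}:L^{3/2}\to L^3$. On $\R^3$ it is convolution with $-x/(4\pi|x|^3)$, acting by Clifford multiplication. It is bounded by the Hardy--Littlewood--Sobolev inequality. Every $\va\in L^3$ with $D\va\in L^{3/2}$ equals $\cg D\va$, because harmonic functions in $L^3(\R^3)$ vanish. In all cases $\cg$ is symmetric, and its norm is $1/\Lambda(M)$. By the Calder\'on--Zygmund estimate, $\nabla\cg$ is bounded on $L^{3/2}$.

\begin{Lem}\label{aubin}
Let $M$ be closed. Then $\Lambda(M)\le\Lambda(\R^3)$. For each $\vr>0$ there is $C$ such that
\[
\Lambda(\R^3)\|\va\|_3\le(1+\vr)\|D\va\|_{3/2}+C\|\va\|_{3/2}.
\]
\end{Lem}

\begin{proof}
Use normal coordinates and the Bourguignon--Gauduchon trivialization. The Dirac operators of $M$ and $\R^3$ then differ by terms bounded by $C|x|^2|\nabla\va|+C|x||\va|$ \cite[Proposition 3.2]{AGHM}. By the Calder\'on--Zygmund and H\"older inequalities, the two Sobolev quotients of a spinor supported in a ball of radius $r$ agree up to a factor $1+O(r^2)$.

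Compactly supported spinors suffice to compute $\Lambda(\R^3)$, and the Euclidean quotient is scale invariant. This gives the first claim. For the second, take $C^1$ functions $\zeta_i\ge0$ with small supports and $\sum\zeta_i^{3/2}=1$. Then $\|\va\|_3^{3/2}\le\sum\|\zeta_i\va\|_3^{3/2}$. Apply the local inequality to each $\zeta_i\va$ and use Minkowski's inequality.
\end{proof}

The next proof follows Lieb's method \cite{Li}. See \cite{FL2} for related existence results.

\begin{Prop}\label{exist}
The infimum $\Lambda=\Lambda(M)$ is attained if $M=\R^3$, or if $M$ is closed and $\Lambda<\Lambda(\R^3)$. A positive multiple of any extremal is the first component of a solution of \eqref{sys} with $\int|\va|^3=\int|\chi|^3=\Lambda^3$.
\end{Prop}

\begin{proof}
For $\psi\in L^3\setminus\{0\}$ put $\psi^*=|\psi|\psi/\|\psi\|_3^2$. This is a unit vector in $L^{3/2}$. If $\|f\|_{3/2}=1$, then
\begin{equation}\label{iter}
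\|\cg(\cg f)^*\|_3\ge\int\inp{\cg(\cg f)^*}f=\|\cg f\|_3 .
\end{equation}
Let $f_i$ be a maximizing sequence of unit vectors for $\cg$. By \eqref{iter}, so is $g_i=(\cg f_i)^*$.

On $\R^3$, Hedberg's inequality \cite{He} gives
\[
|\cg g|\le C(\mathcal Mg)^{1/2}\Big(\sup_{y,r}\frac1r\int_{B_r(y)}|g|\Big)^{1/2},
\]
where $\mathcal M$ is the maximal operator. Since $\mathcal M$ is bounded on $L^{3/2}$, after translations and dilations we may assume that $\int_{B_1}|g_i|$ is bounded away from zero.

In both cases Rellich's theorem gives a subsequence along which $\cg f_i$ converges almost everywhere. Thus $g_i\to g$ almost everywhere and weakly. Passing to a further subsequence, $\cg g_i\to\cg g$ almost everywhere.

We claim that $g\neq0$. On $\R^3$ this holds because $g_i\to g$ in $L^1(B_1)$. On a closed manifold, $g=0$ would give $\cg g_i\to0$ in $L^{3/2}$. Lemma \ref{aubin} would then give $\Lambda(\R^3)\le\Lambda$.

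Put $\mu=\|g\|_{3/2}^{3/2}\in(0,1]$. The Brezis--Lieb lemma \cite{BL} gives $\|g_i-g\|_{3/2}^{3/2}\to1-\mu$ and
\[
\Lambda^{-3}=\|\cg g\|_3^3+\lim\|\cg(g_i-g)\|_3^3\le\Lambda^{-3}\big(\mu^2+(1-\mu)^2\big).
\]
Hence $\mu=1$, and $g$ is a maximizer.

For any maximizer $f$ equality holds in \eqref{iter}. So $\va=\cg f$ and $\chi=\cg\va^*$ both have norm $1/\Lambda$, and $f=\chi^*$ by the equality case of H\"older's inequality. The pair $(\Lambda^2\va,\Lambda^2\chi)$ is the required solution.
\end{proof}

\subsection{Regularity}

\begin{Lem}\label{reg}
Let $M$ be closed, and let $\Psi=(\va,\chi)\in L^3$ solve \eqref{sys}. Put $\rho=|\Psi|$. Then $\Psi\in C^2$ and
\[
\int_{\{\rho>0\}}\frac{|\nabla\Psi|^2}\rho<\infty .
\]
Moreover, the set $\{\rho>0\}\setminus\Omega$ has measure zero.
\end{Lem}

\begin{proof}
We have $\Psi\in W^{1,3/2}$ and $D\Psi=Q\Psi$ with $Q\in L^3$. Fix $q\in(3/2,3)$. Split $Q=Q_1+Q_2$, with $Q_2$ bounded and $Q_1$ so small in $L^3$ that $D-Q_1$ is invertible both from $W^{1,3/2}$ to $L^{3/2}$ and from $W^{1,q}$ to $L^q$. Since $Q_2\Psi\in L^q$, we get $\Psi\in W^{1,q}$. The map $z\mapsto|z|z$ is locally $C^{1,1}$, so $L^q$ and Schauder estimates give $\Psi\in C^2$.

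The tensor $P_X=\nabla_X\Psi+\frac13X\cdot D\Psi$ satisfies $\sum E_j\cdot P_{E_j}=0$ and $|P|\le|\nabla\Psi|$. Hence $|P_X|^2\le\frac23|\nabla\Psi|^2$ for unit $X$. It follows that $|\nabla\rho|^2\le\frac34|\nabla\Psi|^2+C\rho^4$. For $\rho_\vr=(\rho^2+\vr^2)^{1/2}$ we obtain
\[
\dv\nabla\rho_\vr\ge\frac{|\nabla\Psi|^2}{4\rho_\vr}-C,
\]
with $C$ independent of $\vr$. Integrate and let $\vr\to0$.

Almost everywhere on $\{u=0\}$ we have $\nabla\va=0$, and therefore $w=0$. The same holds with $u$ and $w$ exchanged.
\end{proof}

\section{Proof of the main results}

\subsection{The reduced problem: the weights}

In this subsection $t$ is a real variable and a dot denotes $d/dt$. Besides $c$ and $s$ we use
\[
\sa=\frac1{\cosh t},\quad \theta=\tanh t,\quad \ell=\frac{\theta s}c,\quad \Pi=4-3\sa^2+\sa^3=(1+\sa)(2-\sa)^2\in[2,4].
\]
Note that $\dot\sa=-\sa\theta$ and $\dot\theta=\sa^2$. From $c=(2\cosh t-1)\cosh\frac t2$ and $s=(2\cosh t+1)\sinh\frac t2$ we get
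\begin{equation}\label{ids}
\begin{gathered}
2c^2\sa^3=\Pi,\qquad 2s^2\sa^3=(1-\sa)(2+\sa)^2,\\
\ell=1-\frac{\sa^2}{2-\sa}=\frac{(1-\sa)(2+\sa)}{2-\sa},\qquad (s-c\theta)^2=\tfrac12\sa(1-\sa).
\end{gathered}
\end{equation}
In particular $1-\sa\le\ell\le1-\sa^2/2$. Define
\[
H(t)=c(t)^2\int_t^\infty\Big(\sa^3-\frac{3\pi}{8c^2}\Big),\qquad H_\infty=\frac23-\frac\pi8<\frac5{18}.
\]
Since $\int_0^\infty\sa^3=\pi/4$ and $\int_0^\infty c^{-2}=2/3$, the function $H$ is odd. With $Lf=\dot f-3\frac scf=c^2(f/c^2)^{\cdot}$, it solves
\begin{equation}\label{ode}
LH=\frac{3\pi}8-\frac\Pi2=-3H_\infty+\frac{\sa^2(3-\sa)}2 .
\end{equation}
The integrand in the definition of $H$ is $(3H_\infty+O(\sa^2))c^{-2}$. Hence $H=H_\infty+O(e^{-2t})$ and $\dot H=O(e^{-2t})$ as $t\to\infty$.

\begin{Lem}\label{Hbounds}
For all $t$ we have $|H|\le H_\infty|\theta|$ and $\dot H\ge\frac1{12}\sa^2(7-5\sa)$.
\end{Lem}

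\begin{proof}
By parity and continuity we may take $t>0$. From \eqref{ids} and \eqref{ode},
\[
L(H-H_\infty\theta)=\sa^2\Big[\frac{3-\sa}2-H_\infty\Big(1+\frac3{2-\sa}\Big)\Big].
\]
The bracket increases with $t$. So $(H-H_\infty\theta)/c^2$, which vanishes at $0$ and at $\infty$, first decreases and then increases. Thus $H\le H_\infty\theta$. The bound $H\ge0$ will follow from the second claim.

Put $f=\frac1{12}\sa^2(7-5\sa)$ and
\[
N=f-LH=3H_\infty-\tfrac{11}{12}\sa^2+\tfrac1{12}\sa^3,\qquad H_1=\frac{cN}{3s}.
\]
Then $\dot H-f=3\frac sc(H-H_1)$ and $L(H-H_1)=f-\dot H_1$. Since $(H-H_1)/c^2\to0$ at infinity, it suffices to prove $\dot H_1\ge f$.

We have $(c/s)^{\cdot}=-3/(2s^2)$ and $\dot N=\frac1{12}\sa^2\theta(22-3\sa)$. Using \eqref{ids},
\begin{align*}
72\sa s^2(\dot H_1-f)
&=\Pi\ell\,(22-3\sa)-3(1-\sa)(2+\sa)^2(7-5\sa)-36\sa N\\
&=(1-\sa)(2+\sa)(2+25\sa-10\sa^2+3\sa^3)-36\sa N .
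\end{align*}
Since $3H_\infty<5/6$, we have $12N\le(1-\sa)(10+10\sa-\sa^2)$. Hence the last expression is at least
\[
(1-\sa)(4+22\sa-25\sa^2-\sa^3+3\sa^4)\ge(1-\sa)(4+22\sa-26\sa^2)\ge0 .\qedhere
\]
\end{proof}

Fix a parameter $\eta\in[\frac35,\frac34]$. Define the weights
\[
S=c\sa,\qquad Z=-S\theta-\frac{3\eta H}c,\qquad \gamma_\pm=\frac{S\pm Z}2,\qquad k=\frac{\sa^2\theta}{15},
\]
and the coefficients
\begin{gather*}
a=-\frac S8-\frac{\dot Z}2-\frac{\dot S^2}{2S},\qquad
\beta=-\frac{cS+sZ}2-c\dot Z-s\dot S,\\
m=(c^2+s^2)S+2csZ,\qquad q=\frac49c^2a-\frac m6 .
\end{gather*}

\begin{Lem}\label{weights}
We have
\begin{equation}\label{wid}
\beta-\eta\dot H=\tfrac43ca,\qquad
\tfrac49c^2a+\tfrac12m+2\eta sH=\tfrac23\Big[(1-\eta)S^3+\tfrac{3\pi}8\eta c\Big].
\end{equation}
Moreover $\gamma_\pm>0$, and
\begin{equation}\label{wineq}
a\ge\frac3{32c},\qquad \frac1{\gamma_+}+\frac1{\gamma_-}\le\frac{16}{c\sa^3},\qquad q\ge\frac{c\sa^2}{30}(5\sa-3).
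\end{equation}
\end{Lem}

\begin{proof}
Let $d=s-c\theta$. Then $\dot S=\frac12S\theta+\frac32\sa d$ and
\[
\dot Z=-\dot S\theta-c\sa^3-\frac{3\eta}c\Big(\dot H-\frac{3s}{2c}H\Big).
\]
Substituting, and using $c-s\theta=c\sa^2-\theta d$, we find
\begin{align*}
a&=\frac38c\sa^3-\frac{9\sa d^2}{8c}+\frac{3\eta}{2c}\Big(\dot H-\frac{3s}{2c}H\Big),\\
\beta&=\frac12c^2\sa^3-\frac32\sa d^2+3\eta\Big(\dot H-\frac scH\Big),\\
m&=c\sa d^2+c^3\sa^3-6\eta sH .
\end{align*}
This gives the first identity in \eqref{wid}. By \eqref{ids},
\[
a=\frac3{8c}\Big(2-3\sa^2+2\sa^3+4\eta\dot H-6\eta\frac scH\Big),\qquad
m=c\Big(2-\sa^2-6\eta\frac scH\Big).
\]
Hence the left side of the second identity is $\frac23c(\frac\Pi2+\eta LH)$. Now apply \eqref{ode} and $c\Pi/2=S^3$. We also obtain
\[
q=\frac c3\big(2\eta\dot H-\sa^2(1-\sa)\big),
\]
and the bound for $q$ follows from Lemma \ref{Hbounds} and $\eta\ge\frac35$.

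Since $\eta\le\frac34$, Lemma \ref{Hbounds} gives $6\eta|H|\le\frac54|\theta|$. Therefore
\[
\tfrac83ca\ge2-3\sa^2+2\sa^3-\tfrac54\ell\ge\tfrac34-\tfrac{19}8\sa^2+2\sa^3\ge\tfrac14 .
\]
The cubic has its minimum at $\sa=19/24$, where it exceeds $0.253$.

Finally $Z/S=-\theta-6\eta H\sa^2/\Pi$, so $|Z/S|\le|\theta|(1+\frac{5\sa^2}{4\Pi})$. Using $\theta^2\le\Pi/4$, $\sa^2\theta^2\le1/4$ and $\Pi\ge2$, we get
\[
1-\frac{Z^2}{S^2}\ge\sa^2\Big(1-\frac{5\theta^2}{2\Pi}-\frac{25\sa^2\theta^2}{16\Pi^2}\Big)
\ge\sa^2\Big(1-\frac58-\frac{25}{256}\Big)\ge\frac{\sa^2}4 .
\]
This proves $\gamma_\pm>0$. The remaining bound follows because $\gamma_+^{-1}+\gamma_-^{-1}=4S/(S^2-Z^2)$.
\end{proof}

\subsection{Comparison with the reduced problem}

Let $M$ be as in Theorem \ref{thmB}, and let $(\va,\chi)$ be a nontrivial solution of \eqref{sys}. From now on the weights are evaluated at $t=\log(w/u)$. Define $v\ge0$ by
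\[
v^2=\frac{u^3+w^3}{u^2+w^2},
\]
with $v=0$ where $\rho=0$. Then $v^2=bS$ on $\Omega$. For the pair \eqref{bubble} we have $v^2=3/(1+|x|^2)$, so $v$ is a Yamabe minimizer in that case. On $\Omega$ put
\[
\cx=b\gamma_+\,\om+b\gamma_-\,\om'+(kp^2-\eta H)\,j .
\]

\begin{Prop}\label{point}
On $\Omega$ we have
\begin{equation}\label{key}
2|\nabla v|^2+\tfrac14\Scal\,v^2+\dv\cx\le\tfrac23\Big[(1-\eta)v^6+\tfrac{3\pi}{16}\eta\,(u^3+w^3)\Big].
\end{equation}
Equality at a point forces $p=0$, $B=B'=0$ and $\nabla t=\frac23bc\,\nu$ there.
\end{Prop}

\begin{proof}
Put $T=\nabla t/b$ and $\kappa=\nabla\log b$. By Lemma \ref{struct}, $\om=\om_+-\kappa$ and $\om'=\om_--\kappa$, where
\[
\om_\pm=\pm b\big(\tfrac12T-(c\pm s)\nu\big).
\]
Formula \eqref{divom} gives
\begin{align*}
\dv(b\gamma_+\om)={}&b\gamma_+\Big[\tfrac23b^2(c+s)^2p^2+\tfrac12|\om_+|^2-\tfrac12|\kappa|^2-|B|^2-\tfrac14\Scal\Big]\\
&+b\dot\gamma_+\inp{\nabla t}{\om_+-\kappa}.
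\end{align*}
The formula for $\dv(b\gamma_-\om')$ is the same, with $\gamma_-$, $c-s$, $\om_-$, $B'$ in place of $\gamma_+$, $c+s$, $\om_+$, $B$. Also
\[
2|\nabla v|^2=\tfrac12bS|\kappa|^2+b\dot S\inp\kappa{\nabla t}+\frac{b\dot S^2}{2S}|\nabla t|^2 .
\]
Add these three formulas and $\frac14\Scal\,v^2$. Since $\gamma_++\gamma_-=S$, all terms containing $\kappa$ or $\Scal$ cancel. The sum is $b^3$ times
\[
-a|T|^2+\beta\inp\nu T+m\Big(\frac12+\frac{p^2}6\Big)-\frac{\gamma_+|B|^2+\gamma_-|B'|^2}{b^2}.
\]
Write $y=|\nu|^2=1-p^2$. By Lemma \ref{struct}, $\dv((kp^2-\eta H)j)$ is $b^3$ times
\[
(\dot kp^2-\eta\dot H)\inp\nu T+2\eta sH-2skp^2+\tfrac43skp^2y+\frac{2kp}b(B'-B)(\nu,\nu).
\]

Let $\mathcal R$ be the left side of \eqref{key} minus the right side, and put $U=T-\frac23c\nu$. Recall that $v^6=b^3S^3$ and $u^3+w^3=2b^3c$. By \eqref{wid},
\begin{equation}\label{R}
\frac{\mathcal R}{b^3}=I_1+I_2-p^2I_3,
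\end{equation}
where
\begin{align*}
I_1&=-a|U|^2+\dot kp^2\inp\nu U,\\
I_2&=\frac{2kp}b(B'-B)(\nu,\nu)-\frac{\gamma_+|B|^2+\gamma_-|B'|^2}{b^2},\\
I_3&=q+2sk-y\big(\tfrac23c\dot k+\tfrac43sk\big).
\end{align*}

The terms $I_1$ and $I_2$ are concave in $U$, $B$ and $B'$, and we maximize in these variables. We have $\dot k=\sa^2(3\sa^2-2)/15$, so $|\dot k|\le\sa/15$. With $p^2y\le1/4$ and \eqref{wineq} this gives
\[
I_1\le\frac{\dot k^2p^4y}{4a}\le\frac2{675}\,c\sa^2p^2 .
\]
By \eqref{tf}, \eqref{wineq} and \eqref{ids},
\[
I_2\le\frac23k^2p^2\Big(\frac1{\gamma_+}+\frac1{\gamma_-}\Big)
\le\frac{32}{675}\,c\sa^2p^2\,\frac{2\sa^2\theta^2}\Pi\le\frac8{675}\,c\sa^2p^2 .
\]
Finally $sk=c\sa^2\ell/15$ and $\ell\ge1-\sa$, so
\[
\frac{30I_3}{c\sa^2}\ge5\sa-3+\Big(4-\frac83y\Big)(1-\sa)-\frac43y(3\sa^2-2).
\]
The right side is affine in $y\in[0,1]$. It equals $1+\sa$ at $y=0$, and $1+\frac{11}3\sa-4\sa^2\ge\frac23$ at $y=1$. Thus $I_3\ge c\sa^2/45$.

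Altogether $\mathcal R\le-\frac1{135}b^3c\sa^2p^2\le0$. If $\mathcal R=0$, then $p=0$, and \eqref{R} gives $U=0$ and $B=B'=0$.
\end{proof}

\begin{Lem}\label{integ}
The function $v$ belongs to $H^1(M)$. Put $\cv=\int_Mv^6$ and $\ce=\int_Mu^3=\int_Mw^3$. For every $\eta\in[\frac35,\frac34]$,
\begin{equation}\label{int}
\tfrac14Y(M)\,\cv^{1/3}\le\tfrac23\Big[(1-\eta)\cv+\tfrac{3\pi}8\eta\,\ce\Big].
\end{equation}
If equality holds, then $v$ is a Yamabe minimizer and \eqref{key} is an equality on $\Omega$.
\end{Lem}

\begin{proof}
The two integrals defining $\ce$ agree by Lemma \ref{struct}. The function $v$ is continuous, and $|\nabla v|^2\le C|\nabla\Psi|^2/\rho$ on $\{\rho>0\}$. So $v\in H^1$ by Lemma \ref{reg}.

We next show that $\cx$ extends to a locally Lipschitz field on $\{\rho>0\}$. The field $u^2\om$ extends to a $C^1$ field on $M$, because
\[
\inp{u^2\om}X=\inp{X\cdot\va}{D\va}-\inp\va{\nabla_X\va}.
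\]
The same is true of $w^2\om'$. Since $1-\theta=2u^2/\rho^2$ and $\sa=2uw/\rho^2$, we have
\[
\frac{b\gamma_+}{u^2}=\frac{v^2}{\rho^2}\Big(1-\frac{12\eta Hw^2}{\Pi\rho^2}\Big),\quad
\frac{b\gamma_-}{w^2}=\frac{v^2}{\rho^2}\Big(1+\frac{12\eta Hu^2}{\Pi\rho^2}\Big),\quad
kp^2=\frac{4\theta\inp\va\chi^2}{15\rho^4}.
\]
Because $\dot H=O(e^{-2|t|})$, the function $H(\log(w/u))$ is locally Lipschitz on $\{\rho>0\}$. This proves the extension property. It also gives $|\cx|\le C(|\nabla\Psi|+\rho^2)$.

By Lemma \ref{reg}, \eqref{key} holds almost everywhere on $\{\rho>0\}$. Multiply it by $\zeta(\rho/\vr)$, where $\zeta$ is smooth and nondecreasing, $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. After integration by parts, the divergence term is bounded by
\[
C\int_{\{\vr\le\rho\le2\vr\}}\Big(\frac{|\nabla\Psi|^2}\rho+\rho^3\Big),
\]
which tends to zero by Lemma \ref{reg}. Since $\mathcal R\le0$, monotone convergence gives
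\[
\int_M2|\nabla v|^2+\tfrac14\Scal\,v^2=\tfrac23\Big[(1-\eta)\cv+\tfrac{3\pi}8\eta\,\ce\Big]+\int_\Omega\mathcal R .
\]
The left side is at least $\frac14Y(M)\cv^{1/3}$, and both claims follow.
\end{proof}

\subsection{The energy bound and the extremal profile}

Estimate \eqref{int} involves both $\cv$ and $\ce$. We eliminate $\cv$ by using two values of $\eta$.

\begin{Lem}\label{energy}
We have $\ce\ge\ce_0$. If $\ce=\ce_0$, then equality holds in \eqref{int}.
\end{Lem}

\begin{proof}
Put $\cv_0=(\frac38Y(M))^{3/2}$, $r=(\cv/\cv_0)^{1/3}>0$ and $\delta=\ce/\ce_0$. Then \eqref{int} reads
\begin{equation}\label{rd}
r\le(1-\eta)r^3+\eta\delta .
\end{equation}
On $\Omega$ we have $v^6=\frac\Pi4(u^3+w^3)$, so $\ce\le\cv\le2\ce$. In other words,
\[
\frac8{3\pi}\delta\le r^3\le\frac{16}{3\pi}\delta .
\]
Suppose that $\delta\le1$. Then $r<6/5$ and $\delta<\frac65r^3$.

If $r>1$, take $\eta=\frac34$ in \eqref{rd}. We get
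\[
3\delta\ge4r-r^3=3+(r-1)(3-r-r^2)>3,
\]
a contradiction.

If $r<1$, take $\eta=\frac35$. Then $5r\le2r^3+3\delta<\frac{28}5r^3$, so $r>0.9$. Hence
\[
3\delta\ge5r-2r^3=3+(1-r)(2r^2+2r-3)>3,
\]
again a contradiction.

Thus $r=1$. Now \eqref{rd} gives $\delta=1$, with equality in \eqref{rd}.
\end{proof}

\begin{Lem}\label{rigid}
If $\ce=\ce_0$, then a conformal diffeomorphism onto $S^3$ takes $(\va,\chi)$ to a pair \eqref{bubble}.
\end{Lem}

\begin{proof}
By Lemmas \ref{integ} and \ref{energy}, $v$ is a nonnegative Yamabe minimizer. Such a function is smooth and positive \cite{LP}. Hence $\rho>0$ on $M$, and $\Omega$ is dense. Replace $g$ by $v^4g$ and transform the solution accordingly. Then $v\equiv1$, that is, $b=1/(c\sa)$, and $\ce=\ce_0$ still holds.

By Lemma \ref{integ} and Proposition \ref{point}, on $\Omega$ we have
\[
p=0,\qquad B=B'=0,\qquad \nabla t=\frac2{3\sa}\nu .
\]
Put $\Phi=\va/\rho$ and $\Xi=\chi/\rho$, so that $\Xi=-e^t\nu\cdot\Phi$. Since $\nabla\log u=(\theta-\frac{3s}{2c}-\frac12)\nabla t$, Lemma \ref{struct} gives $\om=-\frac23e^t\nu$. Also $\nabla\log|\Phi|=-\frac13e^t\nu$. The last assertion of Lemma \ref{unit} now yields the first equation in
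\begin{equation}\label{kill}
\nabla_X\Phi=-\tfrac13X\cdot\Xi,\qquad \nabla_X\Xi=-\tfrac13X\cdot\Phi .
\end{equation}
The second follows by exchanging $\va$ and $\chi$. By continuity, both hold on $M$.

The function $\theta=|\Xi|^2-|\Phi|^2$ satisfies $|\nabla\theta|^2=\frac49(1-\theta^2)$ and is not constant. Differentiating twice with \eqref{kill} gives $\nabla^2\theta=-\frac49\theta g$. By Obata's theorem \cite{Ob}, a closed connected manifold with a nonconstant solution of this equation is the round sphere of radius $3/2$.

At a minimum point of $\theta$ we have $\theta=-1$, so $\Xi=0$ and $|\Phi|=1$. Identify $M$ with $(\R^3\cup\{\infty\},9(1+|x|^2)^{-2}dx^2)$ by an orientation preserving isometry that sends this point to the origin. The pair \eqref{bubble} has $v\equiv1$ in this metric and energy $18\pi=\ce_0(S^3)$. So it also yields a solution of \eqref{kill}. For a suitable $\psi_0$ the two solutions agree at the origin, and hence everywhere. Finally, $v\equiv1$ gives $\rho=(|\Phi|^3+|\Xi|^3)^{-1}$. Thus the two pairs coincide.
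\end{proof}

\begin{proof}[Proof of the main theorems]
We have $Y(S^3)=6(2\pi^2)^{2/3}$, so $\ce_0(S^3)=18\pi$. Stereographic projection takes $L^3$ solutions of \eqref{sys} on $\R^3$ to solutions on $S^3$. The pole is removable, because cut-off functions at scale $\vr$ have gradients of size $O(\vr)$ in $L^{3/2}$. Theorem \ref{thmB}\,(1) now follows from Lemmas \ref{energy} and \ref{rigid} and the example \eqref{bubble}.

By Proposition \ref{exist}, $\Lambda(\R^3)$ is attained, and every extremal gives a solution on $S^3$ with $\ce=\Lambda(\R^3)^3$. Hence $\Lambda(\R^3)^3\ge18\pi$, and \eqref{bubble} shows equality. Lemma \ref{rigid} identifies the extremals. Conversely, all the spinors listed in Theorem \ref{thmA} give equality, by conformal invariance. This proves Theorem \ref{thmA}.

For Theorem \ref{thmB}\,(2), Lemma \ref{aubin} gives $\Lambda(M)^3\le18\pi$. If this is strict, then $\Lambda(M)$ is attained by Proposition \ref{exist}, and part (1) applies. Otherwise we use the theorem of Aubin and Schoen \cite{LP}: $Y(M)\le Y(S^3)$, with equality only if $M$ is conformal to the round sphere. It gives $\ce_0\le18\pi=\Lambda(M)^3$, with the same equality case.
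\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $\va=F\cdot\psi_0$ with $|\psi_0|=1$ we have $|\va|=|F|$ and $|D\va|^2=|\dv F|^2+|\curl F|^2$. So \eqref{main} gives (1), and (2) is the case $F=\nabla f$. Equality holds in both for the gradient field $x/(1+|x|^3)$, which corresponds to $\chi_0$.

For (3) we may assume $V_1,V_2\in L^3$. By \eqref{main} and H\"older's inequality,
\[
(18\pi)^{1/3}\|\va\|_3\le\|V_1\|_3\|\chi\|_3,\qquad (18\pi)^{1/3}\|\chi\|_3\le\|V_2\|_3\|\va\|_3 .
\]
Neither component vanishes, and we multiply the two inequalities. Equality holds for $V_1=|\chi_0|$ and $V_2=|\va_0|$.
\end{proof}

\end{document}
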